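\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\newtheorem{fcor}[fthm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\sA}{\mathscr A}
\newcommand{\sG}{\mathscr G}
\newcommand{\sM}{\mathscr M}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sW}{\mathscr W}
\newcommand{\sY}{\mathscr Y}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathcal End}
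\newcommand{\Hom}{\mathcal Hom}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\la}{\lambda}
\newcommand{\bla}{\boldsymbol\lambda}
\newcommand{\be}{\mathbf e}
\newcommand{\tC}{\widetilde C}

\title{Verlinde numbers and quantum $K$-theory of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Verlinde/Grassmannian correspondence proposed in [Ruan-Zhang, Peking Math. J. {\bf 6} (2023)] in all ranks and all genera, and lift it from Euler characteristics to cohomology groups. Namely, the space of parabolic theta functions of rank $n$ and level $l$ is the entire virtual cohomology of a natural vector bundle on a Quot scheme. Then, we show that the Quot scheme can be replaced with the space of stable maps from a fixed curve to the Grassmannian. This realizes Verlinde numbers as the top coefficients of quantum $K$-theoretic correlation functions with level structure.
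\end{abstract}

\section*{Introduction}

Let $C$ be a smooth projective curve of genus $g$ over $\C$ with distinct points $p_1,\ldots,p_k$. Let $X$ be the Grassmannian of $n$-dimensional quotients of $\C^N$, and let $l$ be a positive integer.

Gepner \cite{Gep91} and Witten \cite{Wit95} found that the Verlinde numbers of $\mathrm{GL}(n)$ at level $l$ are governed by the geometry of $X$. The cohomological form of this relation, in which $N=n+l$, is now well understood (\cite{Agn95,Bel08,MO07}). Since Verlinde numbers are holomorphic Euler characteristics, one also expects a $K$-theoretic form (cf. \cite{KW13}). Ruan-Zhang \cite{RZ23} formulated it by means of their level structure \cite{RZ18} on quantum $K$-theory \cite{Lee04}.

To state it, we attach a dominant weight $\la^i$ of $\mathrm{GL}(n)$ with $\la^i_1-\la^i_n\le l$ to each $p_i$. A family $\cE$ of rank $n$ bundles on $C$ defines a vector bundle
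$$\cV:=(\det R\pi_*\cE)^{-l}\otimes\bigotimes_{i=1}^k\mathbb S_{\la^i}(\cE_{p_i})$$
on its base. In particular, $\cV$ lives on the stack $\Bun(d)$ of bundles of degree $d$, and on the Quot scheme $\sQ(d)$ that compactifies the space of degree $d$ maps $C\to X$. The scalar automorphisms of $\cE$ act on $\cV$ with weight
$$c:=|\bla|-l\chi_d,\qquad\text{where}\quad|\bla|:=\sum_{i,j}\la^i_j\quad\text{and}\quad\chi_d:=d+n(1-g).$$
The (conjectural) Verlinde/Grassmannian correspondence is the equality
\begin{equation}
\chi^{\vir}(\sQ(d),\cV)=\dim H^0(\Bun(d),\cV)\label{VG}
\end{equation}
for $c=0$, $N\ge n+l$, and $d$ large. Here one achieves $c=0$ by placing a suitable power of the determinant at one of the points. The RHS of (\ref{VG}) is the $\mathrm{GL}(n)$ Verlinde number. Ruan-Zhang proved (\ref{VG}) for $n\le2$ through a sequence of flips in the style of Thaddeus \cite{Tha94}. The LHS has also been studied by torus localization \cite{SZ24} and by wall-crossing for gauged maps \cite{HH23}, but we are not aware of a proof of (\ref{VG}) in higher rank.

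We prove a stronger assertion, that determines each cohomology group:

\begin{fthm}[$\doteq$ Corollary \ref{quot-cor}]\label{fquot}
Assume that $N\ge n+l$, $d\ge0$, $\chi_d>0$, and $\sum_i\la^i_n\ge0$. If $c=0$, then the pullback yields
$$H^0(\Bun(d),\cV)\stackrel{\cong}{\longrightarrow}H^0_\vir(\sQ(d),\cV),\qquad\text{and}\qquad H^{j}_\vir(\sQ(d),\cV)=0\quad(j\neq0).$$
If $c<0$, then $H^\bullet_\vir(\sQ(d),\cV)=0$. In particular, $(\ref{VG})$ holds for all $n$ and $g$.
\end{fthm}

The bound on $N$ in Theorem \ref{fquot} cannot be lowered (\S\ref{subsec:ex}). If we ask only for large $d$, then $N>(n-1)(n+l)/n$ suffices (Corollary \ref{asym}). This extends the range of \cite{RZ23} also in rank two.

Gromov-Witten invariants are defined by stable maps. Let $\sG(d)$ be the graph space of degree $d$ stable maps to $X$ whose domain is $(C,p_1,\ldots,p_k)$ with rational trees attached. In general, there is no morphism from $\sG(d)$ to $\sQ(d)$ that extends the identity on honest maps (\cite{PR03}). We nevertheless have:

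\begin{fthm}[$\doteq$ Theorem \ref{graph}]\label{fgraph}
Assume that $N>n+l$ and $l\ge\la^i_1\ge\cdots\ge\la^i_n\ge0$ for each $i$. For every $d$, we have an isomorphism of graded vector spaces
$$H^\bullet_\vir(\sG(d),\cV)\cong H^\bullet_\vir(\sQ(d),\cV).$$
\end{fthm}

Comparisons of this kind between Euler characteristics are the subject of the $K$-theoretic quasi-map wall-crossing of Zhang-Zhou \cite{ZZ20} (see also \cite{RZ18,RZ23}). The point of Theorem \ref{fgraph} is that it holds in each cohomological degree. The two theorems together give:

\begin{fcor}[$\doteq$ Corollary \ref{poly}]
In the setting of Theorem \ref{fgraph}, the correlation function
$$\sum_{d\ge0}Q^d\,\chi^\vir(\sG(d),\cV)$$
is a polynomial in $Q$ of degree at most $d_0:=|\bla|/l+n(g-1)$. If $|\bla|>0$ and $d_0$ is a non-negative integer, then the coefficient of $Q^{d_0}$ is the Verlinde number.
\end{fcor}

We compare two spaces by embedding both as open substacks of a third one, and by showing that the local cohomology along each complement vanishes for weight reasons. This technique is due to Teleman \cite{Tel00}, and was developed in \cite{HL15,BFK19}. For Theorem \ref{fquot}, we do not follow the chain of moduli spaces of stable pairs. A single intermediate stack is enough: it consists of bundles with $N$ sections such that the quotient by the subbundle spanned by the sections has no small slopes. For Theorem \ref{fgraph}, we trade rational tails for base points one degree at a time, following \cite{Tod11,CKM14}. There we let the trivial bundle of rank $N$ deform, as in \cite{Cam19}, so that all the stacks involved become smooth.

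The paper has four sections. Section one fixes the notation and presents the vanishing criterion. Sections two and three prove Theorems \ref{fquot} and \ref{fgraph}, respectively. Section four contains consequences, and examples that test the bounds on $N$.

The curve $C$ is smooth and fixed throughout. We make no assertion about the behavior of these isomorphisms along the boundary of the moduli space of curves.

\section{Preliminaries}

All stacks are algebraic stacks over $\C$. We fix positive integers $n$, $l$, and $N\ge n$, and a connected pointed curve $(C,p_1,\ldots,p_k)$ as in the introduction.

\subsection{Vector bundles and Verlinde numbers}

A dominant weight is a sequence of integers $\la=(\la_1\ge\cdots\ge\la_n)$. We say that it has level $l$ if $\la_1-\la_n\le l$. Let $\mathbb S_\la$ be the corresponding Schur functor, normalized by $\mathbb S_{(1,0,\ldots,0)}(E)=E$. Every coordinate of every weight of $\mathbb S_\la(\C^n)$ lies between $\la_n$ and $\la_1$.

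Let $\bla=(\la^1,\ldots,\la^k)$ be a collection of dominant weights. We define $\cV$, $|\bla|$, $\chi_d$, and $c$ by the formulas in the introduction, where $\pi$ is the projection from the universal curve. The formula for $\cV$ makes sense for a bundle on any family of pointed nodal curves. We also set
$$\sigma:=\sum_{i=1}^k\la^i_n.$$

\begin{thm}[Teleman \cite{Tel98}; for $H^0$ see \cite{BL94,Pau96}]\label{BWB}
Assume that each $\la^i$ has level $l$. On the stack of $\mathrm{SL}(n)$-bundles on $C$, the bundle $\cV$ has no higher cohomology. The dimension of its space of sections is the dimension $v_g(\bla)$ of the space of $\mathfrak{sl}(n)$ conformal blocks of level $l$ with weights $\bla$.\hfill$\Box$
\end{thm}

We recall the standard passage to $\mathrm{GL}(n)$.

\begin{cor}\label{GL}
If $c\ne0$, then $H^\bullet(\Bun(d),\cV)=0$. If $c=0$ and each $\la^i$ has level $l$, then $H^{>0}(\Bun(d),\cV)=0$ and
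$$\dim H^0(\Bun(d),\cV)=(l/n)^g\,v_g(\bla,(l^j)),$$
where $0\le j<n$ satisfies $d+j\equiv0\bmod n$, and $(l^j)$ is the partition with $j$ parts equal to $l$.
\end{cor}

\begin{proof}
The first assertion holds as the scalars act with weight $c$. Assume $c=0$, and pick an unmarked point $q\in C$. The stack of inclusions $E\subset E'$ with $E'/E\cong\C_q^{\oplus j}$ is a Grassmann bundle over both $\Bun(d)$ and $\Bun(d+j)$. On this stack, we have
$$\det R\Gamma(E)^{-l}=\det R\Gamma(E')^{-l}\otimes\det(E'/E)^l.$$
By the Borel-Weil theorem, we may replace $(d,\bla)$ with $(d+j,(\bla,(l^j)))$. Thus, we can assume that $n$ divides $d$.

Tensoring with a Poincar\'e bundle defines a map $\Bun_{\mathrm{SL}(n)}\times\mathrm{Pic}^{d/n}(C)\to\Bun(d)$. After removing the scalar automorphisms, that act trivially on $\cV$, it becomes a finite \'etale cover of degree $n^{2g}$. The pullback of $\cV$ is $\cV\boxtimes L$, where $L$ is numerically $nl$ times the theta divisor. The line bundle $L$ has $(nl)^g$ independent sections and no higher cohomology. Hence, Theorem \ref{BWB} implies the assertion.
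\end{proof}

\subsection{Quot schemes and graph spaces}

Let $\sQ(d)$ be the moduli space of pairs $(E,s)$, where $E\in\Bun(d)$ and $s:\cO_C^{\oplus N}\to E$ is generically surjective. By dualizing $s$, it is a Quot scheme.

Let $\mathfrak M$ be the stack of nodal curves $\tC$ obtained by attaching trees of projective lines to $C$, together with smooth points $\tilde p_i\in\tC$ lying over $p_i$. The stack $\mathfrak M$ is smooth, and the singular curves form a normal crossing divisor. The normal line of the branch given by a node is the tensor product of the two tangent lines at that node. We call $C\subset\tC$ the main component. Nodes and marked points are called special points.

The graph space $\sG(d)$ classifies $\tC\in\mathfrak M$ with a degree $d$ map to $X$ such that $\tC\to C\times X$ is a stable map. Here $\cE$ is the pullback of the universal quotient bundle, and the Schur functors in $\cV$ are evaluated at the points $\tilde p_i$. For $(g,k)=(0,3)$, we have $\sG(d)=\overline M_{0,3}(X,d)$.

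Both spaces are open in a stack of maps to $[\mathrm{Hom}(\C^N,\C^n)/\mathrm{GL}(n)]$, either from $C$ or from the universal curve over $\mathfrak M$. We equip them with the derived structures coming from these mapping stacks (see \cite{STV15}). We write $H^\bullet_\vir$ for the cohomology of a vector bundle on the derived enhancement. Its Euler characteristic $\chi^\vir$ is the one defined by the virtual structure sheaf of \cite{Lee04}. For $g=0$, both spaces are unobstructed and $H^\bullet_\vir$ is the usual sheaf cohomology. In the proofs, we compute $H^\bullet_\vir$ by Koszul complexes on smooth stacks.

\subsection{Contractions and local cohomology}\label{subsec:loc}

We set $\Theta:=[\mathrm{Spec}\,\C[t]/\Gm]$, where the function $t$ has degree one. A {\it contraction} of a stack $S$ is a morphism $\kappa:\Theta\times S\to S$ whose restriction to $\{1\}\times S$ is isomorphic to the identity. We call $\kappa(0,x)$ the limit of a point $x\in S(\C)$. For a vector bundle $\cG$ on $S$, the fiber of $\kappa^*\cG$ at $(0,x)$ is a graded vector space. The degrees that occur for some $x$ are called the {\it weights} of $\cG$.

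\begin{lem}\label{contr}
Let $S$ be a stack of finite type with a contraction. If all the weights of $\cG$ are positive, then $H^\bullet(S,\cG)=0$.
\end{lem}

\begin{proof}
Over a smooth affine chart $\mathrm{Spec}\,R\to S$, the bundle $\kappa^*\cG$ is a finitely generated graded $R[t]$-module $M$. The quotient $M/tM$ lies in positive degrees, and hence so does $M$. The derived direct image of $\kappa^*\cG$ along the projection $\Theta\times S\to S$ is given by $M_0=0$. Thus, we have $H^\bullet(\Theta\times S,\kappa^*\cG)=0$. The identity of $H^\bullet(S,\cG)$ factors through this space.
\end{proof}

Let $\sY$ be a smooth stack of finite type, and let $\cF$ be a bounded complex of vector bundles on $\sY$. We say that a locally closed subset $S\subset\sY$ is {\it negligible} for $\cF$ if the local cohomology $H^\bullet_S(\sY,\cF)$ vanishes. Excision and the long exact sequence of local cohomology imply the following:
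\begin{itemize}
\item A subset along which $\cF$ is exact is negligible;
\item A subset is negligible if it has a finite filtration by closed subsets whose successive differences are negligible;
\item If $U'\subset U$ are open and $U\setminus U'$ is negligible, then $H^\bullet(U,\cF)\to H^\bullet(U',\cF)$ is an isomorphism.
\end{itemize}

The next criterion is a variant of the argument in \cite[\S2]{Tel00}.

\begin{prop}\label{crit}
Let $S\subset\sY$ be a smooth locally closed substack with normal bundle $\cN$, and let $S'\to S$ be a finite \'etale surjection. Then, $S$ is negligible in each of the following cases:
\begin{enumerate}
\item We have $H^\bullet(S',\cF^a\otimes\det\cN\otimes\Sym^j\cN)=0$ for each term $\cF^a$ of $\cF$ and each $j\ge0$;
\item The stack $S'$ has a contraction for which the weights of $\cN$ are non-negative, and the weights of each $\cF^a\otimes\det\cN$ are positive.
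\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $S$ is closed and of pure codimension. The only nonzero local cohomology sheaf of $\cF^a$ along $S$ has an exhaustive filtration by the order of poles, with graded pieces $\cF^a|_S\otimes\det\cN\otimes\Sym^j\cN$. The cohomology of such a piece on $S$ is a direct summand of its cohomology on $S'$. Since cohomology on $\sY$ commutes with filtered colimits of quasi-coherent sheaves, we obtain the first case. Lemma \ref{contr} reduces the second case to the first.
\end{proof}

Our basic source of contractions is the Rees construction. For a subbundle $A\subset E$ on $C$ with quotient $G$, we consider two graded $\cO_C[t]$-modules
$$R^+(A):=A[t]+tE[t]\qquad\text{and}\qquad R^-(A):=t^{-1}R^+(A).$$
Both are bundles on $\Theta\times C$ that degenerate $E$ to $A\oplus G$, and their formation works in families. The pair $(A,G)$ has weights $(0,1)$ for $R^+(A)$, and $(-1,0)$ for $R^-(A)$. Sections of $A$ extend to invariant sections of $R^+(A)$, and sections of $E$ extend to invariant sections of $R^-(A)$. The line $\det R\Gamma$ has weight $\chi(G)$ for $R^+(A)$. Therefore, the weights of $\cV$ are at least
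\begin{equation}
\sigma\rk G-l\chi(G)\quad\text{for }R^+(A),\qquad\sigma\rk G-l\chi(G)-c\quad\text{for }R^-(A).\label{wtV}
\end{equation}

\section{Relation with Quot schemes}\label{sec:quot}

In this section, the $\la^i$ are arbitrary dominant weights. We establish a comparison between $\Bun(d)$ and $\sQ(d)$ under a numerical condition (Theorem \ref{quot}), of which Theorem \ref{fquot} is a special case.

\subsection{The comparison theorem}

\begin{thm}\label{quot}
Assume that $c\le0$, and that the following condition holds:
\begin{itemize}
\item[$(\ast)$] Let $0\le r<n$ and $\delta\ge0$ be integers, with $\delta=0$ if $r=0$. We set $\eta:=\chi_d-\delta+r(g-1)$. If $l\eta\ge(n-r)\sigma$, then
\begin{equation}
(N-l-r)\eta+(n-r)(\delta+\sigma)>0.\label{ineq}
\end{equation}
\end{itemize}
Then, the pullback $H^\bullet(\Bun(d),\cV)\to H^\bullet_\vir(\sQ(d),\cV)$ is an isomorphism.
\end{thm}

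\begin{cor}\label{quot-cor}
Assume that $N\ge n+l$, $d\ge0$, $\chi_d>0$, and $\sigma\ge0$. If $c<0$, then $H^\bullet_\vir(\sQ(d),\cV)=0$. If $c=0$ and each $\la^i$ has level $l$, then $H^\bullet_\vir(\sQ(d),\cV)$ is $H^0(\Bun(d),\cV)$ placed in degree zero.
\end{cor}

\begin{proof}
In view of Theorem \ref{quot} and Corollary \ref{GL}, we only need to check $(\ast)$. We have $N-l-r>0$ and $\eta\ge0$. Hence, (\ref{ineq}) can fail only if $\eta=\delta=0$. In that case $\chi_d=r(1-g)$ is positive, so that $g=0$ and $d=r-n<0$. This contradicts our assumption.
\end{proof}

The proof of Theorem \ref{quot} occupies the next two subsections, where we assume $c\le0$ and $(\ast)$.

\subsection{An intermediate stack}

For a nonzero bundle $G$ on $C$, we set $\nu(G):=\chi(G)/\rk G$. This is the usual slope shifted by $1-g$. For $a\in\mathbb Q$, we write $E\succeq a$ if every nonzero quotient bundle $G$ of $E$ satisfies $\nu(G)\ge a$. This is an open condition, and it is preserved by extensions and by quotient bundles. It defines an open substack $\Bun^{a}\subset\Bun(d)$ of finite type, that is a finite union of Harder-Narasimhan strata. A bundle generically generated by its sections satisfies $E\succeq1-g$.

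We set
$$\tau:=\sigma/l\qquad\text{and}\qquad\tau_0:=\min\{\tau,1-g\}.$$
We fix an effective divisor $D$ on $C$ with $\deg D>g-1-\tau_0$. By Serre duality, $H^1(C,A(D))=0$ for every bundle $A\succeq\tau_0$.

Let $\sM$ be the stack of pairs $(E,s)$ with $E\in\Bun^{\tau_0}$ and $s\in H^0(C,E(D))^{\oplus N}$. It is a vector bundle over $\Bun^{\tau_0}$. The polar part of $s$ is a section of $\pi_*(\cE(D)|_D)^{\oplus N}$. Let $K$ be its Koszul complex, and set $\cF:=K\otimes\cV$. The complex $\cF$ is exact wherever $s$ has a pole.

For $(E,s)\in\sM$, let $I(s)\subset E$ be the subbundle generically spanned by $s$. We consider three subsets of $\sM$:
$$\sM^\circ:=\{I(s)=E\},\qquad\sA:=\{E/I(s)\succeq\tau\},\qquad\sM^\tau:=\{E\succeq\tau\}.$$
The subsets $\sM^\circ$ and $\sM^\tau$ are open, and they are contained in $\sA$. Since the complex $\pi_*\cE(D)\to\pi_*(\cE(D)|_D)$ represents $R\pi_*\cE$, we have
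\begin{equation}
H^\bullet_\vir(\sQ(d),\cV)=H^\bullet(\sM^\circ,\cF).\label{kos}
\end{equation}

\begin{lem}
The subset $\sA\subset\sM$ is open.
\end{lem}

\begin{proof}
We view $s$ as a map $\cO_C(-D)^{\oplus N}\to E$. A pair lies outside $\sA$ if and only if $\mathrm{coker}\,s$ has a coherent quotient $G$ with $\chi(G)<\tau\rk G$, as dividing $G$ by its torsion preserves this inequality. Since $E\succeq\tau_0$, only finitely many Hilbert polynomials of $G$ occur. The relative Quot schemes of $\mathrm{coker}\,s$ are proper over $\sM$, and hence the complement of $\sA$ is closed.
\end{proof}

\subsection{Removing the two complements}

\begin{prop}\label{low}
The subset $\sA\setminus\sM^\tau$ is negligible for $\cF$. For each $a\le\tau$, the subset $\Bun^a\setminus\Bun^\tau$ is negligible for $\cV$.
\end{prop}

\begin{proof}
Let $Z$ be a Harder-Narasimhan stratum outside $\Bun^\tau$. It is smooth, and its normal space at $E$ is $H^1(C,\End E/\End'E)$, where $\End'E$ consists of the endomorphisms that preserve the filtration (\cite{AB83}). Let $E^+\subset E$ be the step of the filtration formed by the factors with $\nu\ge\tau$, and set $E^-:=E/E^+$. We have $E^-\ne0$ and $\nu(E^-)<\tau$.

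The bundle $E^+\oplus E^-$ also belongs to $Z$. Thus, $R^-(E^+)$ defines a contraction of $Z$. At the limit, the part of $\End E$ of negative weight is $\Hom(E^-,E^+)$, that lies in $\End'E$. Hence, the normal bundle has non-negative weights. By (\ref{wtV}), the weights of $\cV$ are at least
$$l\,(\tau-\nu(E^-))\rk E^--c>0.$$
Proposition \ref{crit} now implies the second assertion.

Let $S$ be the preimage of $Z$ in $\sA$. It is smooth, and its normal bundle is pulled back from $Z$. The sections $s$ extend to $R^-(E^+)$, with limit $(E^+\oplus E^-,(0,\bar s))$, where $\bar s$ is the image of $s$ in $E^-(D)$. The quotient attached to this limit is
$$E^+\oplus E^-/I(\bar s).$$
We have $E^+\succeq\tau$, and the second summand is a quotient of $E/I(s)\succeq\tau$. Hence, the limit lies in $\sA$, and we obtain a contraction of $S$. The weights of $\cE$ are non-positive, so the terms of $K$ have non-negative weights. Therefore, $S$ is negligible by Proposition \ref{crit}.
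\end{proof}

\begin{prop}\label{high}
The subset $\sA\setminus\sM^\circ$ is negligible for $\cF$.
\end{prop}

\begin{proof}
For $0\le r<n$ and $\delta\in\mathbb Z$, let $T_{r,\delta}\subset\sA$ be the subset where $I(s)$ has rank $r$ and degree $\delta$. Only finitely many of them are nonempty, and we consider only these. Let $\widetilde T_{r,\delta}$ be the relative Quot scheme over $\sA$ of subsheaves of $E$ with rank $r$ and degree $\delta$ that contain the image of $s$. It is proper over $\sA$.

The rank of $I(s)$ is lower semi-continuous. Where the rank is constant, the degree is upper semi-continuous by the above properness. Hence, the subsets $T_{r,\delta}$ are the successive differences of a filtration of $\sA\setminus\sM^\circ$ by closed subsets, and
$$W:=\{\rk I(s)>r\}\cup\{\rk I(s)=r,\ \deg I(s)\le\delta\}$$
is open in $\sA$.

Over $W$, a point of $\widetilde T_{r,\delta}$ must be the subbundle $I(s)$ itself. In any family, such a subbundle agrees with the image of $s$ on a fiberwise dense open set, and hence it is determined by $s$. Thus, $\widetilde T_{r,\delta}|_W\to W$ is a proper monomorphism, i.e. a closed embedding. Its image is $T_{r,\delta}$.

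Let $S\subset\widetilde T_{r,\delta}|_W$ be the open substack where $I(s)\succeq1-g$. At a point of $T_{r,\delta}\setminus S$, the sections $s$ must have a pole, and $\cF$ is exact there. It remains to show that $S$ is negligible. We may assume $S\neq\emptyset$, that forces $\delta\ge0$.

The stack $S$ classifies exact sequences $0\to A\to E\to G\to0$ of bundles with $(\rk A,\deg A)=(r,\delta)$, $A\succeq1-g$, and $G\succeq\tau$, together with $s\in H^0(C,A(D))^{\oplus N}$ that generically spans $A$. It is smooth since $H^1(C,A(D))=0$, and $R^+(A)$ defines a contraction of $S$. The number $\chi(G)$ is the number $\eta$ in $(\ast)$, and $G\succeq\tau$ gives $l\eta\ge(n-r)\sigma$.

Comparing the deformation complexes of $S$ and $\sM$, we find that the normal bundle $\cN$ of $S$ is the hypercohomology of
$$\Hom(A,G)\stackrel{s}{\longrightarrow}G(D)^{\oplus N},$$
placed in degrees $-1$ and $0$. Hence, all the weights of $\cN$ are equal to one. Since $\chi(A^*\otimes G)=r\eta-(n-r)\delta$, we have
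$$\rk\cN=(N-r)\eta+(n-r)\delta+N(n-r)\deg D.$$
The weights of the terms of $K$ are at least $-N(n-r)\deg D$. Those of $\cV$ are at least $(n-r)\sigma-l\eta$ by (\ref{wtV}). Adding these three numbers, we see that the weights of $\cF^a\otimes\det\cN$ are bounded below by the LHS of (\ref{ineq}). Thus, Proposition \ref{crit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quot}]
The stack $\Bun(d)$ is the increasing union of the open substacks $\Bun^a$ as $a\to-\infty$. By Proposition \ref{low}, the inverse system of their cohomologies is constant for $a\le\tau$. Hence, we have $H^\bullet(\Bun(d),\cV)\cong H^\bullet(\Bun^\tau,\cV)$.

The projection $\sM^\tau\to\Bun^\tau$ is affine. The direct images of the terms of $\cF$ are sums of the bundles
$$\cV\otimes\Sym^i\bigl(\pi_*\cE(D)^{\oplus N}\bigr)^*\otimes\textstyle\bigwedge^j\bigl(\pi_*(\cE(D)|_D)^{\oplus N}\bigr)^*.$$
The scalars act on such a bundle with weight $c-i-j$. As $c\le0$, it has no cohomology unless $i=j=0$. It follows that the composition
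$$H^\bullet(\Bun(d),\cV)\longrightarrow H^\bullet(\sA,\cF)\longrightarrow H^\bullet(\sM^\tau,\cF)$$
is an isomorphism. The second arrow is an isomorphism by Proposition \ref{low}, and hence so is the first. Finally, $H^\bullet(\sA,\cF)\to H^\bullet(\sM^\circ,\cF)$ is an isomorphism by Proposition \ref{high}, and we conclude by (\ref{kos}).
\end{proof}

\section{Relation with stable maps}

This section is independent of \S\ref{sec:quot}, and imposes no condition on $c$ or $d$. Its goal is the following:

\begin{thm}\label{graph}
Assume that $N>n+l$, and that $l\ge\la^i_1$ and $\la^i_n\ge0$ for each $i$. Then, we have
$$H^\bullet_\vir(\sG(d),\cV)\cong H^\bullet_\vir(\sQ(d),\cV).$$
\end{thm}

We keep these assumptions until the end of the section. In \S\ref{subsec:qm}, we reduce Theorem \ref{graph} to two vanishing assertions. They are proved in \S\ref{subsec:leaf} and \S\ref{subsec:base}.

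\subsection{Quasi-maps on nodal curves}\label{subsec:qm}

We choose a smooth affine variety $B$ with a smooth map to the stack of rank $N$ bundles on $C$, and a point $o\in B$ that represents $\cO_C^{\oplus N}$. After shrinking $B$, the point $o$ is cut out by a regular sequence. From now on, $K$ denotes the Koszul complex of this sequence.

Let $\sY$ be the stack that classifies the following data:
\begin{itemize}
\item a curve $\tC\in\mathfrak M$ and a point of $B$, whose bundle we pull back to a bundle $F$ on $\tC$;
\item a bundle $E$ on $\tC$ of rank $n$ and total degree $d$;
\item a map $s:F\to E$ that is surjective outside finitely many smooth points of $\tC$, called base points.
\end{itemize}
On a component other than the main one, $F$ is trivial. There $E$ has non-negative degree, and the degree is zero only if $s$ is a constant surjection. We require that each such component of degree zero has at least three special points.

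The degree of $E$ on the main component is bounded below, and hence the number of components is bounded. By dualizing $s$, we realize $\sY$ as an open part of a relative Quot scheme over $\mathfrak M\times B$. Thus, $\sY$ is of finite type. We set $\cF:=K\otimes\cV$. Its terms are direct sums of copies of $\cV$.

At a point of $\sY$, we consider the complex
\begin{equation}
\End F\oplus\End E\longrightarrow\Hom(F,E),\qquad(\phi,\psi)\mapsto\psi s-s\phi\label{def}
\end{equation}
in degrees $0$ and $1$. Its cokernel $\cH$ is supported on the base points.

\begin{lem}\label{smooth}
The map $\sY\to\mathfrak M$ is unobstructed, and hence smooth. Its relative tangent space surjects onto $H^0(\tC,\cH)$.
\end{lem}

\begin{proof}
We have $R\Gamma(\tC,\End F)=R\Gamma(C,\End F)$. Hence, the deformations of $(F,E,s)$ are governed by the hypercohomology of (\ref{def}). Since $\tC$ is a curve and $\cH$ has finite support, we have $\mathbb H^2=0$ and a surjection $\mathbb H^1\to H^0(\tC,\cH)$. These properties survive the smooth base change to $B$.
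\end{proof}

A {\it leaf} is a component other than the main one that contains exactly one node. It carries at most one marked point, and hence has positive degree. We call a leaf marked if it carries a marked point, and a base point marked if it is a marked point. The {\it length} of a base point is the length of $\mathrm{coker}\,s$ there.

For $a,b\in\{1,2,\ldots,\infty\}$ with $b=1$ or $a=\infty$, we define $\sY_{a,b}\subset\sY$ by two conditions:
\begin{itemize}
\item unmarked leaves have degree $\ge a$, and unmarked base points have length $<a$;
\item marked leaves have degree $\ge b$, and marked base points have length $<b$.
\end{itemize}
These are open substacks. When $a=\infty$, each tree is a chain whose last component is marked. The points of $\sY_{1,1}$ have no base points, and the points of $\sY_{\infty,\infty}$ satisfy $\tC=C$.

By Lemma \ref{smooth}, $\sY$ coincides with its derived enhancement. Thus, the derived fibers of $\sY_{1,1}$ and $\sY_{\infty,\infty}$ over $o$ are the derived enhancements of $\sG(d)$ and $\sQ(d)$. In other words,
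\begin{equation}
H^\bullet(\sY_{1,1},\cF)=H^\bullet_\vir(\sG(d),\cV),\qquad H^\bullet(\sY_{\infty,\infty},\cF)=H^\bullet_\vir(\sQ(d),\cV).\label{ends}
\end{equation}

We have $\sY_{a,1}=\sY_{\infty,1}$ for $a\gg0$, and $\sY_{\infty,b}=\sY_{\infty,\infty}$ for $b\gg0$. Therefore, we only need to compare two adjacent stacks. We fix $h\ge1$ and one of the two cases
$$(\sY_-,\sY_+):=\begin{cases}(\sY_{h,1},\sY_{h+1,1})&\text{(the unmarked case)},\\(\sY_{\infty,h},\sY_{\infty,h+1})&\text{(the marked case)}.\end{cases}$$
In the unmarked (resp. marked) case, we call an unmarked (resp. marked) leaf of degree $h$, or base point of length $h$, {\it critical}. Let $\sW\subset\sY$ be the open substack defined by the conditions of $\sY_-$, except that critical base points are allowed. Then, $\sW\setminus\sY_-$ is the locus with a critical base point, and $\sW\setminus\sY_+$ is the locus with a critical leaf.

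For a sequence $\be=(e_1,\ldots,e_n)$ of non-negative integers, we set
$$\|\be\|:=\sum_{i=1}^n\binom{e_i+1}{2}\ \ge\ \sum_{i=1}^ne_i.$$

\subsection{Critical leaves}\label{subsec:leaf}

Let $P$ be the variety of generically surjective maps $\cO_{\P^1}^{\oplus N}\to E$, where $E$ has rank $n$ and degree $h$, whose restriction to $0\in\P^1$ is a fixed point of $X$. It is a fiber of a $\mathrm{GL}(N)$-equivariant map to $X$ from an open subset of a smooth Quot scheme. Hence, $P$ is smooth and quasi-projective.

In the unmarked case, let $H\subset\mathrm{Aut}\,\P^1$ be the stabilizer of $0$, and set $\cG:=\det R\Gamma(E(-0))^{-l}$. In the marked case, let $H\cong\Gm$ be the stabilizer of both $0$ and $\infty$, and set $\cG:=\det R\Gamma(E(-0))^{-l}\otimes\mathbb S_{\la^i}(E_\infty)$ for some $i$.

\begin{lem}\label{leaf-loc}
We have $H^\bullet([P/H],\cG\otimes(T_0\P^1)^{j})=0$ for each $j\ge1$.
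\end{lem}

\begin{proof}
Let $z$ be the coordinate of $\P^1$. The substitution $z\mapsto tz$ defines a $\Gm$-action on $P$. The limit of a point for $t\to0$, taken in the Quot scheme, is constant on $\P^1\setminus\{\infty\}$. Hence, it lies in $P$. It has the form $E=\bigoplus_i\cO(e_i\infty)$ with $e_i\ge0$, and $z$ has weight $-1$ in the convention of \S\ref{subsec:loc}.

At such a limit, the sections of $\cO(e_i\infty)$ that vanish at $0$ have the basis $z,\ldots,z^{e_i}$, and the fiber at $\infty$ has weight $-e_i$. Since $\la^i_1\le l$, the weights of $\cG$ are at least $l\|\be\|-l\sum_ie_i\ge0$. The line $T_0\P^1=\C\partial_z$ has weight one.

By Bia{\l}ynicki-Birula \cite{BB73}, $P$ is filtered by the attracting loci of the components of its fixed locus. They are smooth, and their normal bundles have positive weights. Applying Proposition \ref{crit} to each of them, we obtain
$$H^\bullet([P/\Gm],\cG\otimes(T_0\P^1)^j)=0\qquad(j\ge1).$$
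This settles the marked case.

In the unmarked case, the Lie algebra of the unipotent radical of $H$ is $\C z^2\partial_z\cong(T_0\P^1)^*$. The cohomology of a rational $H$-module $M$ is computed by the complex $M^{\Gm}\to(M\otimes T_0\P^1)^{\Gm}$. Thus, the above vanishing for $j$ and $j+1$ implies the assertion.
\end{proof}

\begin{prop}\label{leaf}
The subset $\sW\setminus\sY_+$ is negligible for $\cF$.
\end{prop}

\begin{proof}
Under a specialization in $\sW$, a critical leaf becomes a tree of total degree $h$ all of whose leaves have degree $\ge h$. Such a tree is a chain. A component other than its last one would have degree zero and two special points, that is not allowed. Hence, a critical leaf specializes to a critical leaf, and the number of critical leaves is upper semi-continuous.

Let $S$ be the locus with exactly $m\ge1$ critical leaves. Locally, it is the intersection of the $m$ branches of the boundary given by their nodes. It is smooth by Lemma \ref{smooth}. Let $S'\to S$ be the finite \'etale cover that orders the critical leaves as $L_1,\ldots,L_m$. We denote the node of $L_u$ by $0\in L_u$, and the attaching point on the rest $C'$ of the curve by $x_u$. The normal bundle is
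$$\cN=\bigoplus_{u=1}^mT_0L_u\otimes T_{x_u}C'.$$

We consider the map from $S'$ that remembers only the data on $(C',x_1,\ldots,x_m)$. A base point on $L_u$ automatically has length $\le h$, so the conditions of $\sW$ put no constraint on the leaves. Thus, this map is a fiber bundle with fiber $[P/H]^m$, locally trivial in the smooth topology. By the exact sequence
$$0\to\bigoplus_uE|_{L_u}(-0)\to E\to E|_{C'}\to0,$$
the bundle $\cV\otimes\det\cN\otimes\Sym^j\cN$ is, locally on the base, a sum of exterior products of bundles of the form $\cG\otimes(T_0\P^1)^{j_u}$ with $j_u\ge1$. Its derived direct image vanishes by Lemma \ref{leaf-loc} and the K\"unneth formula. Now the first case of Proposition \ref{crit} applies.
\end{proof}

\subsection{Critical base points}\label{subsec:base}

Let $x$ be a base point of length $h$, and let $u$ be a local coordinate at $x$. Near $x$, the map $s$ has the normal form
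\begin{equation}
(\mathrm{incl},0):\cO^{\oplus n}\oplus\cO^{\oplus(N-n)}\longrightarrow\bigoplus_{i=1}^nu^{-e_i}\cO,\label{nf}
\end{equation}
where $\be$ is a partition of $h$ that we call the type of $x$. From this, we read off
\begin{equation}
\cH_x\cong\Bigl(\bigoplus_{i=1}^nu^{-e_i}\cO/\cO\Bigr)^{\oplus N}\Big/\bigoplus_{e_i>e_j}u^{e_j-e_i}\cO/\cO,\label{Hx}
\end{equation}
where the summand indexed by $(i,j)$ sits in the $(i,j)$-th matrix entry.

The maps of type $\be$, taken modulo $u^{h+1}$, form a single orbit under the changes of frames of $F$ and $E$. The normal space of this orbit is $\cH_x$. Since $u^hE\subset\mathrm{Im}\,s$, a perturbation of $s$ divisible by $u^{h+1}$ is absorbed by a change of the frame of $F$. Thus, a family whose jets along a section lie in this orbit has the form (\ref{nf}) locally. Moving the point $x$ defines a map $T_x\tC\to\cH_x$, that sends $\partial_u$ to the class of $\mathrm{diag}(e_iu^{-1})$. This map is injective by (\ref{Hx}).

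\begin{prop}\label{base}
The subset $\sW\setminus\sY_-$ is negligible for $\cF$.
\end{prop}

\begin{proof}
We first describe the strata. For a point of $\sW$, let $m$ be the number of its critical base points, and let $\rho$ be the sum of $\dim\cH_x$ over them. Under a specialization in $\sW$, critical base points stay critical and distinct, by the bounds on the lengths and because no base point is a node. A change of the type of a point increases $\dim\cH_x$. Hence, $(m,\rho)$ is upper semi-continuous for the lexicographic order. It suffices to treat a level set $S$ with $m\ge1$. Let $W\subset\sW$ be the open substack where $(m,\rho)$ does not exceed its value on $S$.

Let $S'$ classify the points of $S$ with an ordering $x_1,\ldots,x_m$ of the critical base points, where the scheme structure is given by the orbit conditions on the jets. By Lemma \ref{smooth}, these conditions are transversal, and $S'$ is smooth.

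In the unmarked case, $S'$ is closed in the $m$-th fiber power of the universal curve over $W$, with normal bundle $\bigoplus_v\cH_{x_v}$. The map $S'\to W$ is finite, and it is unramified as $T_{x_v}\tC\to\cH_{x_v}$ is injective. The symmetric group $\mathfrak S_m$ acts simply transitively on its nonempty geometric fibers. Thus, $S=S'/\mathfrak S_m$ is a smooth closed substack of $W$. In the marked case, the $x_v$ are among the marked points, and the jet conditions define $S$ in $W$ directly. The pullback of the normal bundle of $S$ to $S'$ is
\begin{equation}
\cN=\bigoplus_{v=1}^m\cH_{x_v}/T_{x_v}\tC\quad\text{(unmarked case)},\qquad\cN=\bigoplus_{v=1}^m\cH_{x_v}\quad\text{(marked case)}.\label{normal}
\end{equation}

Next, we construct a contraction of $S'$. We blow up the family $\tC\times\A^1$ along $x_v\times\{0\}$ for all $v$. Let $\hat x_v$ be the strict transform of $x_v\times\A^1$. In the marked case, it serves as the new marked point. If $u$ is a local equation of $x_v$, then $w:=u/t$ is a local equation of $\hat x_v$.

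Let $\overline E\subset E$ be the bundle that equals $\mathrm{Im}\,s$ near the $x_v$, and equals $E$ elsewhere. We pull back $\overline E$ to the blow-up and enlarge it along each $\hat x_v$ to $\bigoplus_iw^{-e_i}\cO$, using the frame in (\ref{nf}). The result $\widehat E$ does not depend on this frame. Indeed, the $(i,j)$-th entry of a transition matrix is divisible by $u^{e_j-e_i}$ when $e_j>e_i$, and $u=tw$. The map $s$ extends to $\widehat E$, and the whole family is $\Gm$-equivariant. For $t\ne0$, it is the original one.

At $t=0$, each $x_v$ is replaced with a new leaf of degree $h$, that carries a base point $\hat x_v$ of the same type. An old component that contained some $x_v$ is not a leaf of the new curve. It violates the stability condition of $\sY$ exactly when it was a critical leaf. In that case, it now has two nodes and no marked point, and $s$ is a constant surjection on it. We contract all such components by the stabilization procedure for families of maps (\cite[\S3]{BM96}). This procedure is functorial, and hence preserves the equivariance. The resulting family satisfies the conditions of $\sW$, and its critical base points are the $\hat x_v$. Therefore, it defines a contraction of $S'$.

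Finally, we compute the weights. At the limit, $\Gm$ acts only on the new leaves, and $w$ has weight $-1$. We consider one new leaf, with a base point of type $\be$. It contributes the vectors $w^{-1},\ldots,w^{-e_i}$ ($1\le i\le n$) to $R\Gamma(\widehat E)$. The fiber of $\widehat E$ at $\hat x_v$ has the non-negative weights $e_i$, and all the $\la^i$ are partitions. Thus, this leaf contributes at least $-l\|\be\|$ to each weight of $\cV$.

By (\ref{Hx}) with $w$ in place of $u$, the weights of $\cH_{\hat x_v}$ are positive. Their sum is
$$N\|\be\|-\sum_{e_i>e_j}\binom{e_i-e_j+1}{2}\ \ge\ (N-n+1)\|\be\|.$$
The tangent line $\C\partial_w$ has weight one. In view of (\ref{normal}), the weights of $\cN$ are positive, and each new leaf contributes at least
$$(N-n-l+1)\|\be\|-1\ \ge\ 2\|\be\|-1\ >\ 0$$
to each weight of $\cV\otimes\det\cN$. Hence, $S$ is negligible by Proposition \ref{crit}.
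\end{proof}

\begin{proof}[Proof of Theorem \ref{graph}]
By Propositions \ref{leaf} and \ref{base}, both restriction maps
$$H^\bullet(\sY_-,\cF)\longleftarrow H^\bullet(\sW,\cF)\longrightarrow H^\bullet(\sY_+,\cF)$$
are isomorphisms. Finitely many steps of the unmarked case lead from $\sY_{1,1}$ to $\sY_{\infty,1}$, and finitely many steps of the marked case lead from there to $\sY_{\infty,\infty}$. The assertion follows from (\ref{ends}).
\end{proof}

\section{Consequences and examples}

\subsection{Consequences}

\begin{cor}\label{poly}
Under the assumptions of Theorem \ref{graph}, we set $d_0:=|\bla|/l+n(g-1)$.
\begin{enumerate}
\item We have $H^\bullet_\vir(\sG(d),\cV)=0$ for every $d>d_0$;
\item If $|\bla|>0$ and $d_0$ is a non-negative integer, then $H^\bullet_\vir(\sG(d_0),\cV)$ is concentrated in degree zero. Its dimension is $(l/n)^gv_g(\bla,(l^j))$, where $0\le j<n$ and $d_0+j\equiv0\bmod n$.
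\end{enumerate}
\end{cor}

\begin{proof}
We may assume $d\ge0$, as $\sG(d)$ is empty otherwise. We have $c=l(d_0-d)$, and $\chi_d>0$ in both cases. Now apply Theorem \ref{graph}, Corollary \ref{quot-cor}, and Corollary \ref{GL}.
\end{proof}

Every nonzero number $v_g(\bla)$ occurs in Corollary \ref{poly}. Indeed, we can normalize the weights by $\la^i_n=0$, and $v_g(\bla)\ne0$ forces $n$ to divide $|\bla|$. We then add points with weight $(1^n)$ until $|\bla|$ becomes a positive multiple of $nl$, so that $d_0\ge0$ and $j=0$.

\begin{cor}\label{asym}
Assume that $N>(n-1)(n+l)/n$, and fix dominant weights $\la^1,\ldots,\la^{k-1}$ of level $l$. For every sufficiently large $d$ such that $c=0$ for some $\la^k=(e,\ldots,e)$, the cohomology $H^\bullet_\vir(\sQ(d),\cV)$ is $H^0(\Bun(d),\cV)$ placed in degree zero.
\end{cor}

\begin{proof}
It suffices to check $(\ast)$ in Theorem \ref{quot}. As $d\to\infty$, we have $\sigma=l\chi_d/n+O(1)$. For each $r$, the admissible values of $\delta$ lie between $0$ and a number of the form $r\chi_d/n+O(1)$. The LHS of (\ref{ineq}) is an affine function of $\delta$, and its values at these two ends are
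$$\Bigl(N-\frac{r(n+l)}{n}\Bigr)\chi_d+O(1)\qquad\text{and}\qquad\frac{N(n-r)}{n}\chi_d+O(1).$$
Both are positive for large $d$ since $r\le n-1$.
\end{proof}

\subsection{Example: the bounds on $N$}\label{subsec:ex}

Let $n\ge2$, $g=d=0$, and $k=n$, and let $\la^i=(l,0,\ldots,0)$ for each $i$. We have $c=0$ and $\sQ(0)=X$. In terms of the universal quotient bundle $E$, we have
$$\cV=(\Sym^lE)^{\otimes n}\otimes(\det E)^{-l}.$$
This is a sum of bundles $\mathbb S_\mu(E)$ with $\sum_i\mu_i=0$ and $\mu_n\ge-l$. By the Pieri rule, $\mu=0$ occurs exactly once, and $\mu=(l,0,\ldots,0,-l)$ also occurs. By Bott's theorem, $\mathbb S_\mu(E)$ is acyclic if and only if $-N\le\mu_i-i\le-n-1$ for some $i$.

If $N\ge n+l$, then every summand with $\mu\ne0$ is acyclic. Hence, $\chi(X,\cV)=1$, and this is the Verlinde number by Corollary \ref{quot-cor}. If $N=n+l-1$, then a summand with $\mu\ne0$ has nonzero cohomology exactly when $\mu_n=-l$ and $\mu_{n-1}\ge-1$. This cohomology always lies in degree $l-1$, so that $\chi(X,\cV)\ne1$. Therefore, Theorem \ref{fquot} fails for $N=n+l-1$, even at the level of Euler characteristics.

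Next, let $n=l=1$, $N=2$, $g=k=0$, and $d=1$. The graph space is the space $\P^3$ of curves of bidegree $(1,1)$ in $\P^1\times\P^1$. On each such curve we have $H^0(E)=\C^2$ canonically, and hence $\cV$ is trivial. The Quot scheme is also $\P^3$, but there $\cV=\cO(-2)$ is acyclic. Thus, the strict inequality $N>n+l$ cannot be dropped from Theorem \ref{fgraph}.

\end{document}
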